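\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\free}[1]{\mathcal{F}(#1)}
\newcommand{\Lipo}[1]{\mathrm{Lip}_0(#1)}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\conv}{conv}

\title{Lipschitz-free spaces over Banach spaces and quotients with the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Banach space that has an unconditional basis and does not contain $\ell_1$. We prove that every quotient of $X$ whose dual has the approximation property is isomorphic to a complemented subspace of the Lipschitz-free space $\free{X}$. For such $X$, this extends the Godefroy--Kalton lifting theorem to quotients, which need not admit even a bi-Lipschitz embedding into $X$. We also determine the reflexive complemented subspaces of $\free{X}$ when $X$ is $\ell_p$, $L_p$ ($1<p<\infty$) or $C[0,1]$: they are exactly the reflexive quotients of $X$ with the approximation property. The answer for $c_0$ and for the Urysohn space is the same as for $C[0,1]$. In particular, $\free{c_0}$ and the Holmes space contain a complemented copy of $\ell_2$, whereas $\free{\ell_1}$ contains no infinite-dimensional reflexive complemented subspace.
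\end{abstract}

\maketitle

\section{Introduction}

Given a metric space $M$ with base point $x_0$, let $\Lipo{M}$ be the Banach space of real Lipschitz functions on $M$ satisfying $f(x_0)=0$, normed by the least Lipschitz constant $\Lip(f)$. The evaluation functionals $\delta_x$, $x\in M$, generate a closed subspace $\free{M}$ of $\Lipo{M}^*$, called the \emph{Lipschitz-free space}, or free space, over $M$. Its dual is $\Lipo{M}$, and a change of base point does not affect it. Any Lipschitz map $F$ from $M$ into a Banach space with $F(x_0)=0$ induces an operator $\widehat F$ on $\free{M}$, of norm $\Lip(F)$, with $\widehat F\delta_x=F(x)$. We refer to \cite{weaver} for these facts. We say that $Y$ is \emph{complemented in} $Z$ if it is isomorphic to a complemented subspace of $Z$, and quotients are likewise understood up to isomorphism.

Much of the work on free spaces concerns the approximation property (AP) and the bounded approximation property (BAP). Two theorems of Godefroy and Kalton \cite{GK} underlie the subject. The first is that a Banach space $X$ has the BAP if and only if $\free{X}$ does; the analogue for the AP was obtained recently in \cite{AP}. The second is the \emph{lifting theorem}, which implies that every separable $X$ is complemented in $\free{X}$. Godefroy and Ozawa \cite{GO} used the lifting to produce a compact metric space whose free space fails the AP, and H\'ajek, Lancien and Perneck\'a \cite{HLP} produced a Cantor set with this property. By carrying the last example along linear extension operators, Smith and Talimdjioski \cite{ST} showed that metrics whose free spaces fail the AP are dense on every uncountable properly metrisable space.

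These arguments work by locating a prescribed complemented subspace, and they lead to a basic question: \emph{which Banach spaces are complemented in a given free space?} Few answers are available, even over the classical Banach spaces; see \cite[Section 1]{smith} for the resulting difficulty of telling free spaces apart. Every infinite-dimensional free space contains $\ell_1$ as a complemented subspace \cite{CDW}. Dutrieux and Ferenczi \cite{DF} proved that $\free{C(L)}$ is isomorphic to $\free{c_0}$ for every infinite compact metric space $L$. The free space over the Urysohn space $\U$, known as the Holmes space, has the metric approximation property \cite{FW}. More recently, Mason \cite{mason} showed that $\free{\R^n}$ has the Dunford--Pettis property, and C\'uth and Kalenda \cite{CK} showed that $\free{Y}$ is isomorphic to $\free{\ell_2}$ only if the Banach space $Y$ is isomorphic to $\ell_2$.

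In this paper we answer the question for reflexive subspaces. If $X$ has the BAP then there is an evident necessary condition for $Y$ to be complemented in $\free{X}$, namely the AP. There is also an evident sufficient condition for separable $Y$, namely that $Y$ be a Lipschitz retract of $X$. It turns out that the right condition is much weaker than this one: it is enough for $Y$ to be a quotient. Our main results are as follows.

\begin{theorem}\label{thm:lifting}
Let $X$ be a Banach space with an unconditional basis that does not contain $\ell_1$. If $Y$ is a quotient of $X$ and $Y^*$ has the AP, then $Y$ is complemented in $\free{X}$.
\end{theorem}

\begin{theorem}\label{thm:Lp}
Let $1<p<\infty$. Let $X$ be $\ell_p$ or $L_p$, or any reflexive space with an unconditional basis that is isomorphic to $L_p(X)$. A reflexive space $Y$ is complemented in $\free{X}$ if and only if $Y$ has the AP and is a quotient of $X$.
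\end{theorem}

The spaces $L_p(\ell_q)$, $1<q<\infty$, are further examples covered by Theorem \ref{thm:Lp}. The AP cannot be left out of the statement, because $\ell_p$ has quotients that fail it whenever $p\neq2$ \cite{casazza}.

\begin{theorem}\label{thm:universal}
Let $M$ be $c_0$, or $C(L)$ for an infinite compact metric space $L$, or the Urysohn space. A reflexive space $Y$ is complemented in $\free{M}$ if and only if $Y$ has the AP and is a quotient of $C[0,1]$.

The `if' part holds for every metric space $M$ that contains a bi-Lipschitz copy of each compact metric space.
\end{theorem}

Every separable Banach space is a quotient of $\ell_1$. The next result therefore shows that the assumption on $\ell_1$ cannot be dropped from Theorem \ref{thm:lifting}. Since $\ell_1^n$ is a retract of $\ell_1$, it also includes Mason's theorem.

\begin{proposition}\label{prop:l1}
The space $\free{\ell_1}$ has the Dunford--Pettis property. Consequently, every reflexive space complemented in it is finite-dimensional.
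\end{proposition}

We record what the theorems give for sequence spaces.

\begin{corollary}\label{cor}
Let $1<q<\infty$ and $2<p<\infty$. Then $\ell_q$ is complemented in $\free{L_p}$ if and only if $2\le q\le p$, and it is complemented in $\free{c_0}$, or in $\free{\U}$, if and only if $q\ge2$. In particular, $\free{c_0}$ and $\free{\U}$ fail the Dunford--Pettis property.
\end{corollary}

\begin{proof}
For $1\le r\le2$ and $1<s<\infty$, the space $\ell_s$ embeds into $L_r$ if and only if $r\le s\le2$ \cite[Section 6.4]{AK}. Dualise, and apply Theorems \ref{thm:Lp} and \ref{thm:universal}.
\end{proof}

These complemented subspaces do not come from retractions or from extension operators. If $2<q<p$ then $L_p$ contains no bi-Lipschitz copy of $\ell_q$ at all, and no bi-Lipschitz copy of $\ell_2$ in $c_0$ is a Lipschitz retract \cite[Chapter 7]{BL}.

The new construction is Proposition \ref{prop:main}. Like the lifting in \cite{GK}, it takes directional derivatives of a Lipschitz function and averages them against a product measure. In our measure each factor consists of two very close sheets, counted with opposite signs. The factor is wide in directions lying in the kernel of the quotient map, so derivatives in those directions almost cancel. It is thin in the remaining directions, so a Lipschitz map can still distinguish the sheets. The converse implications use a gliding hump argument of Bourgain \cite{bourgain}, versions of which were applied to free spaces in \cite{KP,mason}.

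Section \ref{sec:prelim} contains the notation, the construction and the other preliminary results. The main results are proved in Section \ref{sec:main}, where we also pose an open problem.

\section{Notation and preliminary results}\label{sec:prelim}

All Banach spaces are real. We write $B_X$ for the closed unit ball of $X$, $p'$ for the conjugate exponent of $p$, and $L_p$ for $L_p[0,1]$. The set $\Delta=\{-1,1\}^\N$ carries its uniform probability measure. If $x_0\in K\subseteq M$ then we regard $\free{K}$ as a subspace of $\free{M}$. On bounded subsets of $\Lipo{M}$, the $w^*$-topology is that of pointwise convergence.

A space $Y$ is complemented in $Z$ precisely when there are operators $T\colon Y\to Z$ and $S\colon Z\to Y$ such that $ST$ is invertible. A reflexive space $Y$ is a quotient of $X$ precisely when $Y^*$ embeds into $X^*$. In particular, a reflexive $Y$ is a quotient of $C[0,1]$ precisely when $Y^*$ embeds into $L_1$. We will use the following known results.

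\begin{enumerate}[label=(F\arabic*)]
\item\label{F:bap} If $X$ has the BAP then so does $\free{X}$ \cite[Theorem 5.3]{GK}.
\item\label{F:square} For every Banach space $X$, $\free{X}$ is isomorphic to $\free{X}\oplus\free{X}$ \cite[Theorem 3.1]{kaufmann}.
\item\label{F:tight} If $M$ is complete, $W\subseteq\free{M}$ is weakly compact and $\eta>0$, then $W\subseteq\free{K}+\eta B_{\free{M}}$ for some compact $K\subseteq M$ \cite[Theorem 2.3]{ANPP}.
\item\label{F:rosenthal} Every reflexive subspace of $L_1$ embeds into $L_s$ for some $s\in(1,2]$ \cite{rosenthal}. If $1<r<s\le2$ then $L_s$ is isomorphic to a subspace of $L_r$ on which the $L_1$- and $L_r$-norms are equivalent; this is the embedding by stable variables \cite[Section 6.4]{AK}.
\item\label{F:retract} If $L$ is a compact metric space, then every Lipschitz map from a subset of a metric space $M$ into $C(L)$ has a Lipschitz extension to $M$. Every separable metric space has a bi-Lipschitz copy in $c_0$ \cite[Theorems 1.6 and 7.11]{BL}.
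\item\label{F:urysohn} If $H$ is a compact metric space, then every isometric embedding of a subset of $H$ into $\U$ extends to an isometric embedding of $H$ \cite{huhunaisvili}.
\item\label{F:lemma} If $(s_k)$ is a bounded sequence in $\ell_1$ and $\tau>0$, then there is an infinite set $A\subseteq\N$ such that $\sum_{n\in A\setminus\{k\}}|s_k(n)|<\tau$ for all $k\in A$. This is Rosenthal's lemma \cite[Chapter VII]{diestel}.
\end{enumerate}

We begin with a vector form of the logarithmic flattening in \cite{ST}, which goes back to \cite{GK}. Given $0<r<R$, let $\chi=\chi_{r,R}\colon[0,\infty)\to[0,1]$ equal $1$ on $[0,r]$, equal $\log(R/t)/\log(R/r)$ for $r<t<R$, and vanish on $[R,\infty)$.

\begin{lemma}[{cf.\ \cite[Section 2]{ST}}]\label{lm:flat}
For any vectors $u,v$ in a normed space there is $\theta\in[0,1]$ such that
\[
\big\|\chi(\|u\|)u-\chi(\|v\|)v-\theta(u-v)\big\|\le\frac{\|u-v\|}{\log(R/r)}.
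\]
\end{lemma}

\begin{proof}
We may assume that $s=\|u\|\le\|v\|=t$. With $\theta=\chi(t)$, the left-hand side is $s(\chi(s)-\chi(t))$, which is at most $(t-s)/\log(R/r)$.
\end{proof}

Let $Y$ have a $1$-unconditional finite-dimensional decomposition (FDD) $(Y_n)$, finite or infinite, with non-zero terms and coordinate projections $\pi_n$. We say that an operator $Q\colon X\to Y$ \emph{has martingale liftings} if there are finite-dimensional subspaces $X_n\subseteq X$ with $Q(X_n)=Y_n$, and a constant $C$, with the following property. For every $m$ and every $y\in Y_1+\dots+Y_m$ there are functions $a_n\colon\Delta\to X_n$, $n\le m$, such that $a_n(\sigma)$ depends only on $\sigma_1,\dots,\sigma_{n-1}$, and
\begin{equation}\label{eq:mart}
Qa_n(\sigma)=\pi_ny,\qquad\Big\|\sum_{n\le m}\sigma_na_n(\sigma)\Big\|\le C\|y\|\qquad(\sigma\in\Delta).
\end{equation}
The $a_n$ are not required to depend linearly on $y$. Taking conditional expectations in \eqref{eq:mart} shows that all the partial sums obey the same bound. Changing the sign of $\sigma_n$ then gives $\|a_n(\sigma)\|\le C\|y\|$.

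\begin{proposition}\label{prop:main}
Suppose that $Q\colon X\to Y$ has martingale liftings. Then there are a compact set $K\subseteq X$ containing $0$, and operators $T\colon Y\to\free{K}$ and $S\colon\free{X}\to Y$, such that $ST$ is the identity on $Y$.
\end{proposition}

\begin{proof}
We first define the measure. Put $N_n=X_n\cap\ker Q$, and choose a linear map $J_n\colon Y_n\to X_n$ with $QJ_n=I$, so that $X_n=N_n\oplus J_nY_n$. Choose a unit vector $u_n\in Y_n$. Let $b_1,c_1,b_2,c_2,\dots$ be independent random vectors, where $b_n$ has a $C^1$ density on $Y_n$ supported in $B_{Y_n}$, and $c_n$ has a $C^1$ density $\rho_n$ on $N_n$ supported in $2^{-n}B_{N_n}$. Set
\[
L_n=\sup_{v\in B_{N_n}}\int_{N_n}|\partial_v\rho_n|.
\]
(If $N_n=\{0\}$, take $c_n=0$ and $L_n=0$.) Having fixed these, choose $R_n\in(0,2^{-n}]$ and then $r_n>0$ such that
\begin{equation}\label{eq:param}
R_n\|J_n\|\big(1+L_n(C+\|J_n\|)\big)\le2^{-n},\qquad\log\frac{R_n}{2r_n}=2^n.
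\end{equation}
Define
\[
\xi_n=c_n+r_nJ_nb_n,\qquad\xi=\sum_n\xi_n,\qquad x_\sigma=\sum_n\sigma_nR_nJ_nu_n\quad(\sigma\in\Delta).
\]
Both series converge uniformly, so $0$ and all possible values of $x_\sigma+\xi$ lie in one compact set $K$. Since $Qc_n=0$,
\begin{equation}\label{eq:coords}
\pi_nQ(x_\sigma+\xi)=\sigma_nR_nu_n+r_nb_n.
\end{equation}

Consider the $1$-Lipschitz map $\Phi\colon X\to\free{X}$ given by $\Phi(x)=\E\,\delta_{x+\xi}$. The vector $\xi_n$ has a compactly supported $C^1$ density $p_n$ on $X_n$. Hence, for $v\in X_n$, the derivative $D(x,v)$ of $\Phi$ at $x$ in the direction $v$ exists in norm, and
\begin{equation}\label{eq:derivative}
D(x,v)=-\int_{X_n}\E\,\delta_{x+z+\xi-\xi_n}\,\partial_vp_n(z)\,dz.
\end{equation}
This is continuous in $x$, so $\Phi$ is $C^1$ along every subspace $X_1+\dots+X_m$. Therefore $D(x,\cdot)$ is linear on each of these subspaces, and
\begin{equation}\label{eq:Dnorm}
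\|D(x,v)\|\le\|v\|\qquad(v\in X_1+\dots+X_m).
\end{equation}
By \eqref{eq:derivative}, $D(x_\sigma,v)\in\free{K}$. If $v\in N_n$ then \eqref{eq:derivative} also holds with $N_n,c_n,\rho_n$ in place of $X_n,\xi_n,p_n$. This gives
\begin{equation}\label{eq:kernel}
\|D(x,v)-D(x',v)\|\le L_n\|v\|\,\|x-x'\|\qquad(v\in N_n,\ x,x'\in X).
\end{equation}

For $y\in Y_1+\dots+Y_m$, define
\[
Ty=\sum_{n\le m}\int_\Delta\sigma_nD(x_\sigma,J_n\pi_ny)\,d\sigma\in\free{K}.
\]
This is linear in $y$ and does not depend on $m$. To bound it, take $a_n$ as in \eqref{eq:mart} and put $v_n(\sigma)=J_n\pi_ny-a_n(\sigma)$. Then $v_n(\sigma)\in N_n$ and $\|v_n(\sigma)\|\le(C+\|J_n\|)\|y\|$. We have
\[
Ty=\int_\Delta D\Big(x_\sigma,\sum_{n\le m}\sigma_na_n(\sigma)\Big)\,d\sigma+\sum_{n\le m}\int_\Delta\sigma_nD(x_\sigma,v_n(\sigma))\,d\sigma.
\]
By \eqref{eq:mart} and \eqref{eq:Dnorm}, the first integral has norm at most $C\|y\|$. In the $n$th term of the second sum, integrate first over $\sigma_n$. Changing this sign leaves $v_n(\sigma)$ fixed and moves $x_\sigma$ by at most $2R_n\|J_n\|$. By \eqref{eq:kernel} and \eqref{eq:param}, that term has norm at most
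\[
L_n(C+\|J_n\|)R_n\|J_n\|\,\|y\|\le2^{-n}\|y\|.
\]
Thus $T$ extends to an operator on $Y$ of norm at most $C+1$.

It remains to find a left inverse. Let $\chi_n=\chi_{2r_n,R_n}$, and define $F\colon X\to Y$ by
\[
F(x)=\sum_n\chi_n(\|w_n(x)\|)\,w_n(x),\qquad\text{where }w_n(x)=\pi_nQx-R_nu_n.
\]
The $n$th term has norm at most $R_n$ and vanishes at $x=0$. Given $x,x'\in X$, Lemma \ref{lm:flat} and \eqref{eq:param} provide $\theta_n\in[0,1]$ such that
\[
\|F(x)-F(x')\|\le\Big\|\sum_n\theta_n\pi_nQ(x-x')\Big\|+\sum_n2^{-n}\|\pi_nQ(x-x')\|\le2\|Q\|\,\|x-x'\|.
\]
So $F$ is Lipschitz and $F(0)=0$.

Fix $n$ and $y\in Y_n$, and let $|t|\,\|y\|\le r_n$. Adding $tJ_ny$ to a point does not change $w_j$ for $j\ne n$. By \eqref{eq:coords},
\[
w_n(x_\sigma+\xi+tJ_ny)=(\sigma_n-1)R_nu_n+r_nb_n+ty.
\]
The norm of this vector is at most $2r_n$ if $\sigma_n=1$, and at least $2R_n-2r_n\ge R_n$ if $\sigma_n=-1$. It follows that $\widehat FD(x_\sigma,J_ny)$ equals $y$ in the first case and $0$ in the second. Hence $\widehat FTy=\frac12y$, and we can take $S=2\widehat F$.
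\end{proof}

Let $X$ have a $1$-unconditional basis, and let $(I_n)$ be successive finite intervals that partition $\N$. Write $P_{I_n}$ for the corresponding projections and $X_n$ for their ranges. If $N$ is the closed linear span of subspaces $N_n\subseteq X_n$, we call $X/N$ a \emph{diagonal quotient} of $X$. The non-zero spaces among the $X_n/N_n$ form a $1$-unconditional FDD of $X/N$. The quotient map has martingale liftings: given $y$, choose a preimage $x$ with $\|x\|\le2\|y\|$, and let $a_n$ be the constant $P_{I_n}x$.

The next lemma reduces general quotients to diagonal ones. It uses the blocking techniques of Johnson and Zippin \cite{JZ} and Feder \cite{feder}.

\begin{lemma}\label{lm:blocks}
Let $X$ have a shrinking $1$-unconditional basis, and let $Y$ be a quotient of $X$ such that $Y^*$ has the AP. Then $Y$ is complemented in the direct sum of two diagonal quotients of $X$.
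\end{lemma}

\begin{proof}
Let $Q\colon X\to Y$ be the quotient map, and give $Y$ the quotient norm, so that $Q^*$ is an isometry. Let $P_k$ be the basis projections, with $P_0=0$. As $Y^*$ is separable and has the AP, there are finite-rank operators $S_k$ on $Y$ such that $S_k^*\to I$ strongly \cite[Section 3]{casazza}. Then $(S_kQ-QP_k)^*\to0$ strongly. By \cite[Corollary 3]{kalton}, $S_kQ-QP_k\to0$ weakly in the space of compact operators.

Given $k$, Mazur's theorem therefore yields a finite-rank operator $B$ on $Y$ and $M\in\conv\{P_j:j\ge k\}$ such that $\|BQ-QM\|$ is as small as we please. We can also arrange that $B$ is the identity on $QP_kX$. Indeed, fix beforehand a projection $\Pi$ of $Y$ onto $QP_kX$ and a linear right inverse $J\colon QP_kX\to P_kX$ of $Q$. Replace $B$ by $B+(I-B)\Pi$. The correction is small, because $MJ=J$ and so $(I-B)\Pi=(QM-BQ)J\Pi$.

Start with $k_0=0$, $k_1=1$, $B_0=0$ and $M_0=0$. Inductively choose finite-rank operators $B_n$, operators $M_n$ and integers $k_{n+1}>k_n$ such that
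\begin{enumerate}[label=(\alph*)]
\item $M_n\in\conv\{P_j:k_n\le j\le k_{n+1}\}$ and $\|B_nQ-QM_n\|\le2^{-n}$;
\item $B_nQP_{k_n}=QP_{k_n}$;
\item $\|(I-P_{k_{n+1}})^*Q^*z\|\le2^{-n-1}\|z\|$ for all $z\in B_n^*Y^*+B_{n-1}^*Y^*$.
\end{enumerate}
Condition (c) can be met because the basis is shrinking. For $n\ge1$ put
\[
A_n=B_n-B_{n-1},\qquad I_n=(k_{n-1},k_{n+1}],\qquad X_n=P_{I_n}X,\qquad N_n=X_n\cap\ker A_nQ.
\]
By (a), $\sum_nA_ny=y$ for all $y\in Y$. By (b), $A_nQP_{k_{n-1}}=0$. Together with (c), this gives
\begin{equation}\label{eq:support}
\|Q^*z-P_{I_n}^*Q^*z\|\le2^{-n-1}\|z\|\le2^{-n}\|P_{I_n}^*Q^*z\|\qquad(z\in A_n^*Y^*).
\end{equation}
In particular, a functional on $Y$ that vanishes on $A_nQX_n$ vanishes on $A_nY$. So $A_nQ$ maps $X_n$ onto $A_nY$.

Let $\Gamma$ be either the odd or the even positive integers. The intervals $I_n$, $n\in\Gamma$, partition $\N$, except that $\{1\}$ is left over in the even case. Let $N$ be the closed linear span of the $N_n$, $n\in\Gamma$, together with the first basis vector in the even case. Then $X/N$ is a diagonal quotient. It is enough to factor $\sum_{n\in\Gamma}A_n$ through it, since the two operators of this form add up to the identity.

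The operator $M_n-M_{n-1}$ is diagonal, with entries in $[0,1]$ supported on $I_n$. By (a), it satisfies $\|A_nQP_{I_n}-Q(M_n-M_{n-1})\|\le3\cdot2^{-n}$. By unconditionality, $\sum_{n\in\Gamma}A_nQP_{I_n}$ converges strongly to an operator from $X$ to $Y$. It vanishes on $N$, and so induces an operator $U\colon X/N\to Y$.

For $y=Qx$, let $v_n(y)$ be the unique element of $X_n/N_n$ that $A_nQ$ sends to $A_ny$. The dual of $X_n/N_n$ consists of the functionals $P_{I_n}^*Q^*z$, $z\in A_n^*Y^*$, with their norms in $X^*$. The value of such a functional at $v_n(y)-(P_{I_n}x+N_n)$ is $\pair{Q^*z-P_{I_n}^*Q^*z}{x}$. Hence \eqref{eq:support} gives
\[
\|v_n(y)-(P_{I_n}x+N_n)\|\le2^{-n}\|x\|.
\]
It follows that $Vy=\sum_{n\in\Gamma}v_n(y)$ converges in $X/N$ and that $\|V\|\le2$. By construction, $UV=\sum_{n\in\Gamma}A_n$.
\end{proof}

Spaces of continuous functions need a different argument, in which the $a_n$ do depend on the earlier signs. We use the imaginary part of a Riesz product, a classical device from the theory of lacunary series.

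\begin{lemma}\label{lm:riesz}
Let $Y$ have a $1$-unconditional FDD $(Y_n)$, and suppose that $Y^*$ embeds into $L_s$ for some $s\in(1,2]$. Then there is an operator $Q\colon C(\Delta\times\Delta)\to Y$ that has martingale liftings.
\end{lemma}

\begin{proof}
The space $Y$ is reflexive, and the spaces $Z_n=\pi_n^*Y^*$ form a $1$-unconditional FDD of $Y^*$. Fix $r\in(1,s)$. By \ref{F:rosenthal}, we may regard $Y^*$ as a subspace of $L_r(\Delta)$ on which the given norm is equivalent to both $\|\cdot\|_1$ and $\|\cdot\|_r$. By unconditionality and Khintchine's inequality, $\|\sum z_n\|$ is equivalent to $\|(\sum z_n^2)^{1/2}\|_q$ for $q=1$ and $q=r$, whenever the sum is finite and $z_n\in Z_n$.

Let $\E_n$ be the conditional expectation onto the first $k_n$ coordinates of $\Delta$, and write $\tilde z_n=\E_nz_n$. If $(k_n)$ increases fast enough, then $\|z_n-\tilde z_n\|_r$ is so small that, for some $c>0$,
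\begin{equation}\label{eq:square}
c\|z\|\le\|\Sigma(z)\|_1\le\|\Sigma(z)\|_r\le c^{-1}\|z\|,\qquad\text{where }z=\sum z_n,\quad\Sigma(z)=\Big(\sum\tilde z_n^2\Big)^{1/2}.
\end{equation}

Fix $m$. Let $\mathcal G$ be the set of all sequences $g=(g_n)_{n\le m}$ of functions on $\Delta$ such that $g_n=\E_ng_n$ and $\sum g_n^2\le1$ everywhere. It is compact, convex and symmetric. Define $\Lambda g\in Y_1+\dots+Y_m$ by $\pair{z}{\Lambda g}=\sum_{n\le m}\int g_n\tilde z_n$. We claim that $\Lambda\mathcal G$ contains the ball of $Y_1+\dots+Y_m$ of some radius $c'>0$ that does not depend on $m$.

Choose $\lambda$ with $c^{-r}\lambda^{1-r}=c/2$, and let $z\in Z_1+\dots+Z_m$ have norm one. By \eqref{eq:square}, the integral of $\Sigma(z)$ over $\{\Sigma(z)>\lambda\}$ is at most $c/2$, so its integral over the complement is at least $c/2$. Let $g_n$ equal $\tilde z_n/\lambda$ where $\sum_{j\le n}\tilde z_j^2\le\lambda^2$, and $0$ elsewhere. Then $g\in\mathcal G$ and
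\[
\pair{z}{\Lambda g}\ge\frac1\lambda\int_{\{\Sigma(z)\le\lambda\}}\Sigma(z)^2\ge\frac{c^2}{4\lambda}=:c'.
\]
The claim follows from the Hahn--Banach theorem.

Now define $Q\colon C(\Delta\times\Delta)\to Y$ by
\[
\pair{z}{Qw}=\iint w(t,\omega)\sum_n\omega_n\tilde z_n(t)\,dt\,d\omega .
\]
It is bounded by \eqref{eq:square}. Let $X_n$ consist of the functions $\omega_nh$, where $h$ depends only on $t_1,\dots,t_{k_n}$ and $\omega_1,\dots,\omega_{n-1}$. For such $h$,
\begin{equation}\label{eq:Qn}
\pair{z}{Q(\omega_nh)}=\iint h(t,\omega)\tilde z_n(t)\,dt\,d\omega.
\end{equation}
Hence $Q(X_n)\subseteq Y_n$, and equality holds by the claim.

By the claim and homogeneity, it is enough to verify \eqref{eq:mart} for $y=\Lambda g$, $g\in\mathcal G$, with $C\|y\|$ replaced by an absolute constant. Put
\[
\Pi_n(\sigma)=\prod_{j\le n}\big(1+i\sigma_j\omega_jg_j(t)\big),\qquad a_n(\sigma)=\omega_ng_n(t)\operatorname{Re}\Pi_{n-1}(\sigma).
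\]
Then $a_n(\sigma)\in X_n$, and it depends only on $\sigma_1,\dots,\sigma_{n-1}$. The mean of $\Pi_{n-1}(\sigma)$ over $\omega$ is $1$, so \eqref{eq:Qn} gives $Qa_n(\sigma)=\pi_ny$. Finally, $\sum_{n\le m}\sigma_na_n(\sigma)=\operatorname{Im}\Pi_m(\sigma)$, and $|\Pi_m(\sigma)|^2=\prod_{j\le m}(1+g_j^2)\le e$.
\end{proof}

We turn to the tools needed for the converse implications. Let $K$ be a compact convex subset of a Banach space. For a Lipschitz function $f$ on $K$ and $x\in K$, let $|\nabla f|(x)$ be the limit, as $r\to0$, of the Lipschitz constant of $f$ on $K\cap(x+rB_X)$. The function $|\nabla f|$ is upper semicontinuous, and it is a seminorm in $f$ at each point. Its integral along a segment $[x,y]\subseteq K$ is at least $|f(x)-f(y)|$, so its supremum is $\Lip(f)$. Moreover,
\begin{equation}\label{eq:leibniz}
\big|\nabla\big(\psi f-\psi(x)f\big)\big|(x)\le\Lip(\psi)\|f\|_\infty
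\end{equation}
for every Lipschitz function $\psi$ on $K$. We call a function on $\ell_1$ \emph{cylindrical} if it is a $C^1$ function of finitely many coordinates.

The next proposition says that a weakly compact subset of a free space is almost controlled by a single measure.

\begin{proposition}\label{prop:measure}
Let $X$ be a Banach space, let $W\subseteq\free{X}$ be weakly compact and let $\ep>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a finite measure $\nu$ on a compact convex set $K\subseteq X$ such that
\[
|\pair{f}{\mu}|\le\ep\Lip(f)+\int_K|\nabla f|\,d\nu\qquad(\mu\in W,\ f\in\Lipo{X}).
\]
\item If $X=\ell_1$, then there are such $K$ and $\nu$, and $k\in\N$, for which the inequality holds for all cylindrical $f\in\Lipo{\ell_1}$ with $\max_{i\le k}|\partial_if|$ in place of $|\nabla f|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both parts together. Write $|\nabla f|_k$ for $|\nabla f|$ in case (i) and for $\max_{i\le k}|\partial_if|$ in case (ii). We may assume that $W\subseteq B_{\free{X}}$ and $\eta=\ep/9<\frac12$. Take $K$ from \ref{F:tight}, and enlarge it to a compact convex set that contains $0$. In case (ii), enlarge it so that it is also invariant under the basis projections $P_j$.

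For each $\mu\in W$, choose
\[
\mu'=\sum_ia_i(\delta_{x_i}-\delta_{y_i}),\qquad x_i,y_i\in K,
\]
a finite sum with $\|\mu-\mu'\|\le2\eta$ and $\sum_i|a_i|\|x_i-y_i\|\le2$. Let $\lambda_\mu$ be the sum of $|a_i|$ times length measure on $[x_i,y_i]$. Its mass is at most $2$, and
\begin{equation}\label{eq:lambda}
|\pair{f}{\mu'}|\le\int_K|\nabla f|\,d\lambda_\mu\qquad(f\in\Lipo{K}).
\end{equation}
Let $(z_j)$ be dense in $K$, and finitely supported in case (ii). Join $0$ to $z_j$ by a segment in case (i), and by the polygonal path $0,P_1z_j,P_2z_j,\dots,z_j$ in case (ii). Let $\nu_0$ be the sum over $j$ of $2^{-j}$ times length measure on the $j$th path.

Let $\mathcal L$ be the $w^*$-closure of $\{\lambda_\mu:\mu\in W\}$ in $C(K)^*$. It is compact and metrisable. We claim that each $\lambda\in\mathcal L$ has a neighbourhood $O$, and an integer $k$, such that
\begin{equation}\label{eq:claim}
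\pair{f}{\mu'}\le7\eta+k\int_K|\nabla f|_k\,d(\lambda+\nu_0)
\end{equation}
whenever $\lambda_\mu\in O$ and $f\in B_{\Lipo{X}}$, with $f$ cylindrical in case (ii). Granting this, cover $\mathcal L$ by finitely many such neighbourhoods. Let $\nu$ be the sum of the corresponding measures $k(\lambda+\nu_0)$, and take the largest $k$. The proposition follows, since $\|\mu-\mu'\|\le2\eta$.

Suppose that the claim fails for $\lambda$. Then we can choose inductively increasing integers $k_n\ge8^n$, elements $\mu_n\in W$ with $\lambda_{\mu_n}\to\lambda$, and functions $f_n$ that violate \eqref{eq:claim} for $k_n$ and $\mu_n$. In case (ii), we take $k_{n+1}$ so large that $f_n$ depends only on the first $k_{n+1}$ coordinates. Then
\[
\pair{f_n}{\mu_n'}>7\eta\qquad\text{and}\qquad\int_K|\nabla f_n|_{k_n}\,d(\lambda+\nu_0)\le2\cdot8^{-n}.
\]
By the choice of $\nu_0$, $f_n(z_j)\to0$ for each $j$, so $f_n\to0$ uniformly on $K$. From now on we restrict these functions to $K$. The sets
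\[
C_n=\{x\in K:|\nabla f_n|_{k_n}(x)\ge2^{-n}\}
\]
are closed, and $\lambda(C_n)\to0$. For $x\in K$ and finitely supported scalars $|t_n|\le1$, we have
\begin{equation}\label{eq:sum}
\Big|\nabla\sum_nt_nf_n\Big|(x)\le2\qquad\text{provided that $t_n=0$ whenever $x\in C_n$.}
\end{equation}
This is immediate in case (i). In case (ii), fix $i$. Then $\partial_if_n(x)=0$ if $i>k_{n+1}$, and $|t_n\partial_if_n(x)|\le2^{-n}$ if $i\le k_n$, while at most one $n$ satisfies $k_n<i\le k_{n+1}$. So every partial derivative of $\sum t_nf_n$ at $x$ is at most $2$ in modulus, which gives \eqref{eq:sum}. This inequality passes to subsequences.

We now apply Bourgain's gliding hump argument. Fix $\tau\in(0,1)$. By passing to a subsequence, assume that $(\mu_n)$ converges weakly and that $\sum_n\lambda(C_n)<\tau$. Choose Lipschitz functions $\phi_n\colon K\to[0,1]$ that equal $1$ on a neighbourhood of $C_n$ and satisfy $\sum_n\int\phi_n\,d\lambda<\tau$. By selecting a further subsequence term by term, we can ensure that the functions $\psi_n=\prod_{j<n}(1-\phi_j)$ satisfy
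\[
\Lip(\psi_n)\|f_n\|_\infty\le2^{-n}\tau\qquad\text{and}\qquad\int_K(1-\psi_n)\,d\lambda_{\mu_n}<\tau.
\]
The second inequality is possible because $1-\psi_n\le\sum_{j<n}\phi_j$ and $\lambda_{\mu_n}\to\lambda$. Put $h_n=\psi_nf_n$. By \eqref{eq:leibniz} and \eqref{eq:lambda}, $|\pair{f_n-h_n}{\mu_n'}|\le2\tau$, and hence $\pair{h_n}{\mu_n'}>7\eta-2\tau$.

Let $x\in K$ and let $m$ be the least index with $x\in C_m$, or $\infty$ if there is none. For $n>m$ the function $h_n$ vanishes near $x$. So for finitely supported scalars $|t_n|\le1$, \eqref{eq:leibniz} and \eqref{eq:sum} give
\[
\Big|\nabla\sum_nt_nh_n\Big|(x)\le\Big|\nabla\sum_{n\le m}t_n\psi_n(x)f_n\Big|(x)+\tau\le3+\tau.
\]
Thus $\Lip(\sum t_nh_n)\le3+\tau$. In particular, the sequences $(\pair{h_n}{\mu_k'})_n$, $k\in\N$, are bounded in $\ell_1$. Let $A=\{n_1<n_2<\dots\}$ be given by \ref{F:lemma}. The series $\sum_j(-1)^jh_{n_j}$ converges pointwise on $K$, and its sum extends to $h\in\Lipo{X}$ with $\Lip(h)\le3+\tau$. For every $j$,
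\[
(-1)^j\pair{h}{\mu_{n_j}}\ge7\eta-3\tau-2\eta(3+\tau).
\]
If $\tau$ is small then the right-hand side is positive, which contradicts the weak convergence of $(\mu_n)$.
\end{proof}

We finish this section by applying Proposition \ref{prop:measure} to the derivatives of a Lipschitz map.

\begin{lemma}\label{lm:derivatives}
Let $X$ be separable and have the BAP. Let $S\colon\free{X}\to Y$ be an operator, let $W\subseteq\free{X}$ be weakly compact and let $\ep>0$. Put $E=X^*$. Then there are a finite measure $\nu$ on a compact metric space and a bounded sequence of operators $G_j\colon Y^*\to L_\infty(\nu;E)$ such that
\begin{equation}\label{eq:G}
\sup_{\mu\in W}|\pair{y^*}{S\mu}|\le\ep\|y^*\|+\liminf_j\|G_jy^*\|_{L_1(\nu;E)}\qquad(y^*\in Y^*).
\end{equation}
If $X=\ell_1$ then we can instead take $E=\ell_\infty^k$ for some $k$. In either case, if $E$ is reflexive then all the $G_j$ can be taken equal to a single operator $G$.
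\end{lemma}

\begin{proof}
Let $(P_j)$ be finite-rank operators on $X$ that converge strongly to the identity, with $\|P_j\|\le b$. If $X=\ell_1$, use the basis projections. Let $\phi_j$ be a smooth probability density on $P_jX$ supported in the ball of radius $1/j$. For $y^*\in Y^*$ put $f=S^*y^*$ and
\[
f_j(x)=\int_{P_jX}\big(f(P_jx+z)-f(z)\big)\phi_j(z)\,dz.
\]
Then $f_j$ is $C^1$, it depends linearly on $y^*$, and $\Lip(f_j)\le b\|S\|\|y^*\|$. Also $f_j\to f$ pointwise, and hence in the $w^*$-topology.

Apply Proposition \ref{prop:measure} with $\ep/(1+b\|S\|)$ in place of $\ep$. Let $G_jy^*$ be the restriction of $f_j'$ to $K$, or its first $k$ coordinates if we are using part (ii). Since $|\nabla f_j|\le\|f_j'\|$, applying the proposition to $f_j$ and letting $j\to\infty$ gives \eqref{eq:G}. The same reasoning applies to any sequence whose $j$th term lies in $\conv\{f_i:i\ge j\}$.

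If $E$ is reflexive, let $Gy^*$ be the weak limit of $G_jy^*$ in $L_2(\nu;E)$ along a fixed free ultrafilter. Balls of $L_\infty(\nu;E)$ are weakly closed in $L_2(\nu;E)$, so $G$ is an operator into $L_\infty(\nu;E)$. By Mazur's theorem, there are elements of $\conv\{G_iy^*:i\ge j\}$ that converge to $Gy^*$ in $L_2(\nu;E)$ as $j\to\infty$. Hence \eqref{eq:G} holds for $G$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
After renorming $X$, we may assume that its basis is $1$-unconditional. It is shrinking by James's theorem \cite[Section 3.3]{AK}. By Lemma \ref{lm:blocks}, $Y$ is complemented in the direct sum of two diagonal quotients of $X$. Their quotient maps have martingale liftings, so each of them is complemented in $\free{X}$ by Proposition \ref{prop:main}. The result follows from \ref{F:square}.
\end{proof}

In the remaining proofs we use the following standard fact. If $Y$ is reflexive, $\nu$ is finite and $1\le r<\infty$, then every operator $Y^*\to L_\infty(\nu)$ is compact as an operator into $L_r(\nu)$. Indeed, represent $L_\infty(\nu)$ as a space of continuous functions. Weakly null sequences there are bounded and converge pointwise, so the dominated convergence theorem applies.

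\begin{proof}[Proof of Theorem \ref{thm:Lp}]
If $Y$ is reflexive and has the AP then so does $Y^*$. Thus the `if' part follows from Theorem \ref{thm:lifting}.

Conversely, let $T\colon Y\to\free{X}$ and $S\colon\free{X}\to Y$ satisfy $ST=I$. By \ref{F:bap}, $Y$ has the AP. Apply Lemma \ref{lm:derivatives} to $W=T(B_Y)$ and $\ep=\frac12$. We obtain an operator $G\colon Y^*\to L_\infty(\nu;X^*)$ such that
\[
\|Gy^*\|_{L_1(\nu;X^*)}\ge\tfrac12\|y^*\|\qquad(y^*\in Y^*).
\]
So $G$ is an isomorphic embedding of $Y^*$ into $L_{p'}(\nu;X^*)$. The latter space embeds into $L_{p'}(X^*)=L_p(X)^*$, and therefore $Y$ is a quotient of $L_p(X)$. This settles the case in which $X$ is isomorphic to $L_p(X)$, and in particular the case $X=L_p$.

Now let $X=\ell_p$. Then $L_{p'}(\nu;X^*)$ is the $\ell_{p'}$-sum of copies of $L_{p'}(\nu)$. Each coordinate $G^{(i)}\colon Y^*\to L_{p'}(\nu)$ of $G$ factors through $L_\infty(\nu)$, and so is compact. Given $\tau>0$, choose a conditional expectation $\E_i$ onto a finite $\sigma$-algebra such that $\|G^{(i)}-\E_iG^{(i)}\|\le2^{-i}\tau$. If $\tau$ is small then $y^*\mapsto(\E_iG^{(i)}y^*)_i$ is still an isomorphic embedding. Its range lies in an $\ell_{p'}$-sum of finite-dimensional spaces $\ell_{p'}^{n_i}$. Hence $Y^*$ embeds into $\ell_{p'}$, and $Y$ is a quotient of $\ell_p$.
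\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Let $Y$ be a reflexive quotient of $C[0,1]$ with the AP. Let $M$ contain a bi-Lipschitz copy of every compact metric space; by \ref{F:retract} and \ref{F:urysohn}, all the spaces in the statement do.

By \ref{F:rosenthal}, $Y$ is a quotient of $L_{s'}$ for some $s\in(1,2]$. The Haar basis of $L_{s'}$ is unconditional and shrinking. So, by Lemma \ref{lm:blocks}, $Y$ is complemented in a space $Z$ that has a $1$-unconditional FDD and is a quotient of $L_{s'}\oplus L_{s'}$. In particular, $Z^*$ embeds into $L_s$. Put $X=C(\Delta\times\Delta)$. Lemma \ref{lm:riesz} and Proposition \ref{prop:main} give a compact set $K\subseteq X$ and operators $T\colon Z\to\free{K}$ and $S\colon\free{X}\to Z$ with $ST=I$.

Let $\iota\colon K\to M$ be a bi-Lipschitz embedding, and take $\iota(0)$ as the base point of $M$. By \ref{F:retract}, $\iota^{-1}$ extends to a Lipschitz map $\psi\colon M\to X$. Write $\iota_*$ and $\psi_*$ for the induced operators between free spaces. Then $S\psi_*\iota_*T=I$. Hence $Z$, and with it $Y$, is complemented in $\free{M}$.

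For the converse, suppose first that $Y$ is reflexive and complemented in $\free{X}$, where $X$ is $c_0$ or $C(L)$ and $L$ is any compact metric space. Then $Y$ is separable, and it has the AP by \ref{F:bap}. As in the previous proof, Lemma \ref{lm:derivatives} gives a bounded sequence of operators $G_j\colon Y^*\to L_1(\nu;X^*)$ such that $\liminf_j\|G_jy^*\|\ge\frac12\|y^*\|$. These define an isomorphic embedding of $Y^*$ into an ultrapower of $L_1(\nu;X^*)$. Since $X^*$ is an abstract $L$-space, so are $L_1(\nu;X^*)$ and its ultrapower. The separable space $Y^*$ therefore embeds into $L_1$, and $Y$ is a quotient of $C[0,1]$.

Finally, let $Y$ be reflexive, and let $T\colon Y\to\free{\U}$ and $S\colon\free{\U}\to Y$ satisfy $ST=I$. Fix $\eta>0$ with $2\eta\|S\|<1$. By \ref{F:tight}, there is a compact set $L\subseteq\U$, containing the base point, such that $T(B_Y)\subseteq\free{L}+\eta B_{\free{\U}}$. Let $d$ be the metric of $\U$ and let $D$ be the diameter of $L$.

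The map $\iota\colon\U\to C(L)$ that sends $x$ to the restriction of $d(x,\cdot)$ is $1$-Lipschitz. It embeds $L$ isometrically into the compact set
\[
H=\{u\in C(L):\Lip(u)\le1,\ \|u\|_\infty\le D\}.
\]
There is a $1$-Lipschitz retraction of $C(L)$ onto $H$: send $u$ to $\inf_{y\in L}(u(y)+d(\cdot,y))$ and truncate the result at $\pm D$. By \ref{F:urysohn}, the inverse of $\iota$ on $\iota(L)$ extends to an isometric embedding of $H$ into $\U$. Composing these two maps gives a $1$-Lipschitz map $\psi\colon C(L)\to\U$ such that $\psi\iota$ is the identity on $L$.

Use the image of the base point of $\U$ as the base point of $C(L)$. Then $\psi_*\iota_*$ has norm at most one and fixes $\free{L}$, so $\|S\psi_*\iota_*T-I\|\le2\eta\|S\|<1$. Thus $Y$ is complemented in $\free{C(L)}$, and the previous case applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:l1}]
We must show that $\|S\mu_n\|\to0$ whenever $S\colon\free{\ell_1}\to Y$ is weakly compact and $(\mu_n)$ is weakly null. Weakly compact operators factor through reflexive spaces \cite{DFJP}, so we may assume that $Y$ is reflexive.

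Suppose instead that, after passing to a subsequence, there are $\ep>0$ and $y_n^*\in B_{Y^*}$ with $\pair{y_n^*}{S\mu_n}\ge3\ep$ for all $n$. We may also assume that $y_n^*\to y^*$ weakly. Apply Lemma \ref{lm:derivatives} to $W=\{0\}\cup\{\mu_n:n\in\N\}$ to obtain $G\colon Y^*\to L_\infty(\nu;\ell_\infty^k)$. Then
\[
3\ep\le\pair{y^*}{S\mu_n}+2\ep+\|G(y_n^*-y^*)\|_{L_1(\nu;\ell_\infty^k)}.
\]
The first term on the right tends to $0$. So does the last, because $G$ is compact as an operator into $L_1(\nu;\ell_\infty^k)$. This is a contradiction.

The Dunford--Pettis property passes to complemented subspaces, and no infinite-dimensional reflexive space has it. This gives the second assertion.
\end{proof}

Our construction lifts the quotient $Y$ itself, but not the whole of $\free{Y}$. This leaves the following question.

\begin{problem}
Under the hypotheses of Theorem \ref{thm:lifting}, is $\free{Y}$ complemented in $\free{X}$? In particular, let $1<p<\infty$ with $p\ne2$. If $Y$ is reflexive and $\free{Y}$ is isomorphic to $\free{\ell_p}$, then $Y$ is a quotient of $\ell_p$ with the AP, by Theorem \ref{thm:Lp}. Does every infinite-dimensional quotient of $\ell_p$ with the AP arise in this way?
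\end{problem}

\end{document}
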